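\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ci}{{\mathbb C_\infty}}
\newcommand{\Kb}{{\overline K}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\fC}{\mathfrak C}
\newcommand{\oC}{\overline{\mathfrak C}}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bb}{\mathbf b}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\ord}{ord}
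\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Jac}{Jac}

\title[Universal relations among multiple zeta values]{Universal relations among multiple zeta values in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Thakur's multiple zeta values attached to a curve $X$ over $\Fq$ with a rational point. Chung, Ngo Dac and Pellarin found Eulerian identities which hold on every such curve. We prove a converse: if $X$ has more than $2^{36}q^2w^5$ rational points, then these identities and the $q$-shuffle product generate all the algebraic relations among the multiple zeta values of weight at most $w$. This gives a closed dimension formula, a higher genus counterpart of Zagier's conjecture, and the exact transcendence degree. Over the function field of $X$ itself, the same values satisfy no linear relation at all. The proofs combine Mahler's method, expansions at finite places and a count of special divisors.
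\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Classical multiple zeta values}

The central problem about the real numbers
\[ \zeta(n_1,\dots,n_m)=\sum_{k_1>\dots>k_m>0}k_1^{-n_1}\cdots k_m^{-n_m}\qquad(n_i\geq1,\ n_1\geq2) \]
is to find all their relations. Zagier \cite{Zag94} predicted that those of weight $n_1+\dots+n_m=k$ span a $\mathbb Q$-vector space whose dimension is the coefficient of $x^k$ in $1/(1-x^2-x^3)$. The theory of mixed Tate motives gives the upper bound (see \cite{Bro12}). The lower bound, which says that no relation has been overlooked, is open.

\subsection{Multiple zeta values in positive characteristic}

Fix a smooth, projective, geometrically connected curve $X$ over $\Fq$, with function field $K$, and a point $\infty\in X(\Fq)$. Write $A$ for the ring of functions with no pole away from $\infty$, and $A_+$ for its monic elements. To a tuple $\fs=(s_1,\dots,s_m)$ of positive integers, of \emph{weight} $s_1+\dots+s_m$, Thakur \cite{Tha04} attached the value
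\[ \zeta_A(\fs)=\sum_{\substack{a_1,\dots,a_m\in A_+\\ \deg a_1>\dots>\deg a_m}}\frac1{a_1^{s_1}\cdots a_m^{s_m}}\in K_\infty,\qquad \zeta_A(\emptyset)=1. \]
There are $2^{k-1}$ tuples of weight $k\geq1$. The values multiply by a rule which is the same for all curves, the $q$-shuffle product \cite{Tha10,Che15,IKL23}. In other words, there is a graded $\Fq$-algebra $\fC$, with a basis $Z(\fs)$ indexed by the tuples, such that $\zeta_A:Z(\fs)\mapsto\zeta_A(\fs)$ is a ring homomorphism for every $A$. We construct it in \S\ref{sec:algebra}. The problem is to find the kernel of $\zeta_A$ after extending scalars to $K$ or to $\Kb$.

\subsection*{The genus 0 case}

For $A=\Fq[\theta]$ the problem is solved. Chang \cite{Cha14} showed that all relations are homogeneous. The analogue of Zagier's conjecture, with generating series $(1-x^q)/(1-x-\dots-x^q)$, was proved by Chang, Chen and Mishiba \cite{CCM23} and by Im, Kim, Le, Ngo Dac and Pham \cite{IKL24}. Lai \cite{Lai26} then showed that the values generate a polynomial algebra. Thakur had conjectured that they are linearly independent over $\Fq$. This holds up to weight $2q$ and fails in weight $2q+1$ \cite{IKN26}, and the $\Fq$-linear relations are determined in \cite{HHLL26}.

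\subsection*{The higher genus case}

Much less is known for other curves. Green and Ngo Dac \cite{GND20} treated zeta values of depth one on elliptic curves, and Matsuzuki \cite{Mat23} obtained non-vanishing results. The first relations beyond the $q$-shuffle product were found by Lara Rodr\'iguez and Thakur \cite{LRT20}. Their computations suggested that just one family of Eulerian identities survives from genus $0$. Chung, Ngo Dac and Pellarin \cite{CNP23} established this family for every $A$. In particular, for $i\geq2$ they obtain
\begin{equation}\label{euler}
\zeta_A\big(q-1,(q-1)q,\dots,(q-1)q^{i-1}\big)=\gamma_i\,\zeta_A(q-1)^{(q^i-1)/(q-1)},
\end{equation}
where $\gamma_i$ is an explicit element of the Hilbert class field $H$ of $A$. This relation has weight $q^i-1$. Their work leaves open whether other relations hold on all curves. We know of no published dimension formula in positive genus, even a conjectural one.

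\subsection{Main results}

We show that on a curve with many rational points there are no other relations. For $w\geq1$, let $\fC^{(w)}$ be the subalgebra of $\fC$ generated by the elements of weight at most $w$, and consider the condition
\begin{equation}\label{hyp}
\#X(\Fq)>2^{36}q^2w^5.
\end{equation}
Given $q$ and $w$, it is satisfied by curves of every sufficiently large genus \cite{EHK04}.

\begin{theorem}[Theorem \ref{main}]\label{thmA}
Assume \eqref{hyp}. Then the kernel of $\zeta_A$ on $\fC^{(w)}\otimes\Kb$ is the ideal generated by the relations \eqref{euler} with $q^i-1\leq w$.
\end{theorem}

This describes the polynomial relations of arbitrary degree among the values of weight at most $w$. To state the analogue of Zagier's conjecture, define integers $d_k$ by
\begin{equation}\label{dk}
\sum_{k\geq0}d_kx^k=\frac{1-x}{1-2x}\prod_{i\geq2}\big(1-x^{q^i-1}\big).
\end{equation}

\begin{theorem}[Theorems \ref{dimension} and \ref{overK}]\label{thmB}
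For every $A$, the $\Kb$-span of the multiple zeta values of weight $k$ has dimension at most $d_k$. Assume \eqref{hyp}. Then:
\begin{enumerate}
\item this dimension equals $d_k$ for all $k\leq w$;
\item the multiple zeta values of weight at most $w$ are linearly independent over $K$.
\end{enumerate}
\end{theorem}

So $d_k$ is the exact maximum over all curves. For $q=2$ and $k=1,2,\dots$ it takes the values $1,2,3,7,14,28,55,111$, against $1,1,2,3,5,8,13,21$ in genus $0$. Part (2) says that Thakur's independence conjecture, false in genus $0$, holds in this range, and even over $K$.

We do not determine the relations of a fixed curve in all weights, and we have not optimized \eqref{hyp}. Some hypothesis is needed, and large genus is not enough: a curve of gonality $\gamma$ has a $K$-linear relation in weight less than $q^{2\gamma+2}$ (Proposition \ref{gonality}).

The proof goes as follows. In \S\ref{sec:algebra} we realize $\fC$ as an algebra of functions on flags of $\Fq$-vector spaces. The non-commutative factorization of \cite{CNP23} yields a polynomial subalgebra $\cE$, over which $\fC$ has a basis of iterated sums. In \S\ref{sec:interp} the terms of these sums are interpolated by rational functions on the Hilbert cover of $X$. These are the $F$-functions of Thakur \cite{Tha92,LRT20}. In \S\ref{sec:relations}, a version of Mahler's method shows that an unexpected relation forces one of the sums to telescope.

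The heart of the paper is Theorem \ref{key}: under \eqref{hyp}, a sum of weight at most $w$ telescopes on $X$ only if it telescopes on all flags. This bears on a question of \cite[\S4, (III)]{LRT20}. We are guided by the principle, proved in genus $0$ by Chang and Mishiba \cite{CM19}, that Eulerian values have vanishing analogues at finite places. We compute the polar part of such an analogue at a large prime, and we use the rational points to find an ideal class for which it is non-zero.

\section{Background}

\subsection{Notation}

We write $p$ for the characteristic, $g$ for the genus and $h$ for the class number. A uniformizer $\pi$ of $K_\infty$ is fixed. \emph{Monic} means that the leading coefficient in $\pi$ is $1$, and $\deg=-v_\infty$. We have $H\subset\Kb\subset\Ci$, where $\Ci$ is a completed algebraic closure of $K_\infty$, and $\tau$ is the $q$-th power operator. For a divisor $D$ on $X$ over $\Fq$, the Riemann--Roch space $\cL(D)\subset K$ has dimension $\ell(D)$. We put $\cX=X(\Fq)\setminus\{\infty\}$. An integer is \emph{even} if it is divisible by $q-1$, and \emph{odd} otherwise. A field written as a subscript denotes extension of scalars from $\Fq$.

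\subsection{Power sums}

For a finite $\Fq$-subspace $V$ of a field, $v\notin V$ and $k\geq1$, set
\begin{gather*}
e_V(x)=x\prod_{b\in V\setminus0}\Big(1-\frac xb\Big)=\sum_{i\geq0}\epsilon_i(V)x^{q^i},\\
T_k(V)=\sum_{b\in V\setminus0}b^{-k},\qquad S_k(V,v)=\sum_{b\in V}(v+b)^{-k},\qquad S=S_1.
\end{gather*}
We identify $e_V$ with $\sum\epsilon_i(V)\tau^i$. The identity $1/e_V(x)=\sum_{b\in V}1/(x-b)$ gives $S=1/e_V(v)$ and
\begin{equation}\label{gen}
\frac x{e_V(x)}=1-\sum_{k\geq1}T_kx^k,\qquad \frac S{1-Se_V(x)}=\sum_{k\geq1}S_kx^{k-1}.
\end{equation}
Expanding $1/e_V(x-u)$ at $x=\infty$ gives, for any $u$,
\begin{equation}\label{vanish}
\sum_{b\in V}(u+b)^i=0\qquad(0\leq i<q^{\dim V}-1).
\end{equation}
A comparison of zeros gives
\begin{equation}\label{factor}
e_{V+\Fq v}=(1-S^{q-1}\tau)\,e_V .
\end{equation}

Introduce the graded polynomial rings
\[ \cE=\Fq[\epsilon_1,\epsilon_2,\dots],\qquad R=\cE[S], \]
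where $\epsilon_i$ has weight $q^i-1$ and $S$ has weight $1$. Put $\cE^+=(\epsilon_1,\epsilon_2,\dots)$ and $R^+=SR$. In $\Ci$, all values of $(\epsilon_1,\dots,\epsilon_n,S)$ with $\epsilon_nS\neq0$ come from a pair $(V,v)$. We may therefore view elements of $R_\Ci$ as functions of such pairs. By \eqref{gen}, the $T_k$ generate $\cE$, and the $S_k$ form an $\cE$-basis of $R^+$. For $c\in\cE$ put
\[ (\sigma c)(V,v)=c(V+\Fq v),\qquad \Delta=\sigma-1. \]
By \eqref{factor}, $\Delta$ maps $\cE$ to $R^+$ and preserves weights. Its kernel consists of the constants.

The series $e_V$ is also defined when $V$ is a non-zero ideal of $A$, and \eqref{factor} remains valid with $S=1/e_V(v)$. We shall use the following facts from Hayes' theory \cite[Chapter 7]{Gos96}. One has $e_A=\widetilde\pi^{-1}\exp_\phi\widetilde\pi$, where $\widetilde\pi\in\Ci^\times$ and $\exp_\phi\in H[[\tau]]$ is the exponential of a sign-normalized Drinfeld module of rank one. Moreover, every non-zero ideal of $A$ is homothetic to the kernel of a $\operatorname{Gal}(H/K)$-conjugate of $\exp_\phi$.

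\begin{lemma}\label{hyperplanes}
Let $V$ be a finite $\Fq$-subspace of an algebraically closed field $\Omega$, or let $V=A$ and $\Omega=\Ci$. Let $(l_y)_{y\in J}$ be $2w$ independent linear forms on $V$, and put $V_I=\bigcap_{y\in I}\ker l_y$ for $I\subset J$. If $c\in\cE_\Omega$ is non-zero and homogeneous of weight at most $w$, then $c(V_I)\neq0$ for some $I$.
\end{lemma}

\begin{proof}
Evaluate $c$ at the coefficients of $(1-\alpha_w\tau)^{-1}\cdots(1-\alpha_1\tau)^{-1}e_V$. The result is a polynomial in the $\alpha_j$ of degree at most $w$. It is non-zero: $c$ only involves $\epsilon_1,\dots,\epsilon_w$, and by \eqref{factor} the product $(1-\alpha_1\tau)\cdots(1-\alpha_w\tau)$ runs through all polynomials in $\tau$ of degree at most $w$ with constant term $1$.

For $y\notin I$ we have $e_{V_I}=(1-\alpha\tau)e_{V_{I\cup\{y\}}}$, and distinct $y$ give distinct $\alpha$. Build $I$ in $w$ steps, adding one element each time. At step $j$ more than $w$ values of $\alpha_j$ are available, so one of them keeps the polynomial non-zero.
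\end{proof}

\section{A universal algebra}\label{sec:algebra}

\subsection{Iterated sums}

A \emph{flag} is a sequence $\bv=(v_1,\dots,v_n)$, $n\geq0$, of $\Fq$-linearly independent elements of $\Ci$. We write $V_i$ for the span of $v_1,\dots,v_i$. For $r\in R^+$ and a function $f$ on flags, put
\[ [r|f](\bv)=\sum_{i=1}^nr(V_{i-1},v_i)\,f(v_1,\dots,v_{i-1}). \]
Iterating from the constant function $1$ gives functions $[r_1|\cdots|r_m]$. Define
\[ Z(s_1,\dots,s_m)=[S_{s_1}|\cdots|S_{s_m}], \]
and let $\fC$ be the $\Fq$-span of these functions. Choose a graded complement
\[ R^+=\Delta\cE\oplus M \]
and a homogeneous basis of $M$. A \emph{word} $\bb=(b_1,\dots,b_m)$, $m\geq0$, is a sequence of elements of this basis, and $[\bb]=[b_1|\cdots|b_m]$.

\begin{proposition}\label{free}
The $Z(\fs)$ are linearly independent over $\Ci$. The space $\fC$ is a graded algebra containing $\cE$ and all the $[r_1|\cdots|r_m]$. It is a free $\cE$-module with basis the $[\bb]$.
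\end{proposition}

\begin{proof}
Write a linear relation among the $Z(\fs)$ as $c+\sum_k[S_k|f_k]=0$. The empty flag gives $c=0$. Comparing the flags $\bv$ and $(\bv,v)$ gives $\sum_kS_k(V_n,v)f_k(\bv)=0$. The polar part at $v=0$ shows that each $f_k$ vanishes. Independence follows by induction on the length of the tuples.

Let $\fC'$ be the $\cE$-span of the $[\bb]$. For $c\in\cE^+$, summation by parts gives
\[ [\Delta c|b_1|\cdots|b_m]=c\,[b_1|\cdots|b_m]-[\sigma(c)b_1|b_2|\cdots|b_m], \]
with no last term if $m=0$. By induction on $m$, $[r|b_1|\cdots|b_m]\in\fC'$ for all $r\in R^+$. Since $[r|cf]=[rc|f]$, it follows that $\fC'$ contains all iterated sums. In particular $\fC\subset\fC'$.

If $\cE$ has Hilbert series $E(x)$, then $M$ has Hilbert series
\[ M(x)=\frac{xE(x)}{1-x}-E(x)+1,\qquad\text{so}\qquad\frac{E(x)}{1-M(x)}=\frac{1-x}{1-2x}. \]
Thus the free $\cE$-module on the words has the same Hilbert series as $\fC$. Hence $\fC'=\fC$ and the $[\bb]$ are a basis. Finally, $R^+$ is closed under multiplication, so a product of iterated sums is a sum of iterated sums.
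\end{proof}

Chen's partial fraction computation \cite{Che15} applies to any flag, so the product of $\fC$ is the $q$-shuffle product. We shall not need its explicit form. Iterating \eqref{factor} and using $S^{q-1}=S_{q-1}$, we recover the formula of \cite{CNP23}:
\begin{equation}\label{eps}
\epsilon_i=(-1)^iZ\big(q-1,(q-1)q,\dots,(q-1)q^{i-1}\big).
\end{equation}
The rule $(\sigma f)(\bv;v)=f(\bv,v)$ extends $\sigma$ to a graded ring homomorphism $\fC\to\fC[S]$. It is the identity modulo $S$, and
\begin{equation}\label{shift}
\sigma[b_1|\cdots|b_m]=[b_1|\cdots|b_m]+b_1[b_2|\cdots|b_m].
\end{equation}

For a divisor $D$ and $f\in\fC$, let $f(D)$ be the value of $f$ on a basis of $\cL(D)$ made of monic elements of increasing degrees. It does not depend on this basis. The map $\zeta_A(f)=\lim_df(d\infty)$ is a ring homomorphism sending $Z(\fs)$ to $\zeta_A(\fs)$. The $\zeta_A(\epsilon_i)$ are the coefficients of $e_A=\widetilde\pi^{-1}\exp_\phi\widetilde\pi$, which gives \eqref{euler}. By \eqref{eps}, the relations \eqref{euler} generate a homogeneous ideal $\mathcal I$ of $\cE_\Kb$, with
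\begin{equation}\label{ideal}
\cE_\Kb=\mathcal I\oplus\Kb[\epsilon_1].
\end{equation}

\subsection{A Hopf algebra}

\begin{lemma}\label{invariant}
Let $r\in R^+_\Ci$ be homogeneous. If $[r](\bv)$ depends only on the span of $\bv$, then $r\in\Delta\cE_\Ci$.
\end{lemma}

\begin{proof}
On flags of length $n$, $[r]$ is a $\mathrm{GL}_n(\Fq)$-invariant rational function. By Dickson's theorem it is a rational function of $\epsilon_1,\dots,\epsilon_n$. It is also a polynomial in the $1/b$, $b\in V_n\setminus0$, which are roots of the monic polynomial $x^{q^n}e_{V_n}(1/x)$. So it is integral over $\Ci[\epsilon_1,\dots,\epsilon_n]$, and is therefore a homogeneous element $c_n$ of this ring. Letting $v_{n+1}\to\infty$ shows that $c_{n+1}$ specializes to $c_n$ at $\epsilon_{n+1}=0$. The weight is fixed, so $c_n=c$ for large $n$. Then $[r]=c$ and $r=\Delta c$.
\end{proof}

The algebra $\oC=\fC/\cE^+\fC$ has the words as a basis, and we identify $\fC$ with $\cE\otimes\oC$ as an $\cE$-module. Define an $\cE$-linear map
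\[ \delta:\fC\to\fC\otimes\oC,\qquad \delta[\bb]=\sum_{\bb=\bb'\bb''}[\bb']\otimes\bb''. \]
Deconcatenation is used for a similar purpose in \cite{Lai26}.

\begin{proposition}\label{hopf}
The map $\delta$ is a ring homomorphism. Thus deconcatenation makes $\oC$ a Hopf algebra, whose space of primitive elements is $M$. It is a polynomial algebra, and $\fC$ is a polynomial algebra over $\cE$ on homogeneous generators $\xi_1,\xi_2,\dots$.
\end{proposition}

\begin{proof}
Extend $\delta$ to $\fC[S]$, linearly in $S$. By \eqref{shift}, $\delta\sigma=(\sigma\otimes1)\delta$. We show by induction on the total weight that $\mu(f,f')=\delta(ff')-\delta(f)\delta(f')$ vanishes. The coefficients of $S,S^2,\dots$ in $\sigma f$ have smaller weight than $f$, so
\[ (\sigma\otimes1)\mu(f,f')=\mu(\sigma f,\sigma f')=\mu(f,f'). \]
Hence $\mu(f,f')$ is constant as a function of the flag. On the empty flag $\delta$ is the projection $\fC\to\oC$, so the constant is $0$.

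We claim that $\oC$ is reduced. Otherwise, take a non-zero homogeneous element of least weight whose $p$-th power vanishes. Since Frobenius is injective in smaller weights, it is a primitive element $m\in M$. As $[m]^p=[m^p]$, we get $m^p\in\Delta\cE$, that is, $[m]^p\in\cE$. Lemma \ref{invariant} gives $m\in\Delta\cE\cap M=0$, a contradiction.

By Borel's theorem \cite[Theorem 7.11]{MM65}, a connected graded commutative Hopf algebra of finite type over a perfect field is a tensor product of algebras with one generator. So $\oC$ is a polynomial algebra. Homogeneous lifts of its generators generate $\fC$ over $\cE$, and they do so freely by comparison of Hilbert series.
\end{proof}

\subsection{A formal criterion}

Let $r\in R^+_\Ci$ be homogeneous of weight $k$. We now find a test for $r$ to lie in $\Delta\cE_\Ci$. Write $r=\sum_{j\geq1}c_jS_j$, with $c_j\in\cE_\Ci$ of weight $k-j$. Then $c_j=0$ unless $k-j$ is even. At $u=0$ we have the expansions
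\begin{align*}
S_j(V,u)&=u^{-j}+\sum_{i\geq0}\tbinom{-j}iT_{i+j}(V)u^i,\\
T_j(V+\Fq u)&=T_j(V)+\sum_{\alpha\in\Fq^\times}\alpha^{-j}S_j(V,u),\\
S_j(V+\Fq u,v)&=\sum_{i\geq0}\sum_{\alpha\in\Fq}\tbinom{-j}iS_{i+j}(V,v)(\alpha u)^i.
\end{align*}
They show that $r(V+\Fq u,v)=\sum_{j\in\mathbb Z}r_j(V,v)u^{-j}$, with $r_j\in R^+_\Ci$ of weight $k-j$. Clearly $r_j=0$ unless $j$ is even. For $j\geq1$ put $\partial_jr=\Delta c_j-r_j$.

\begin{lemma}\label{curvature}
Suppose that $\partial_jr=0$ for all $j\geq1$ with $k-j$ even. If $k$ is odd, then $r\in\Ci S_k$. If $k$ is even, then $r\in\Delta\cE_\Ci$.
\end{lemma}

\begin{proof}
If $k$ is odd and $k-j$ is even, then $r_j=0$. So $\Delta c_j=0$, and $c_j=0$ for $j<k$.

Let $k$ be even. Then all the $\partial_jr$ vanish, and $r(V,v)$ depends only on $V$ and $V+\Fq v$. Fix $V$ and consider the rational function
\[ \kappa(u,v)=r(V,v)+r(V+\Fq v,u)-r(V,u)-r(V+\Fq u,v). \]
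Its coefficient of $u^{-j}$ is $(\partial_jr)(V,v)$ for $j\geq1$, so it has no pole along $u=0$. It is antisymmetric and invariant under translations by $V$. It also satisfies $\kappa(u,v)=\kappa(u',v)-\kappa(u',u)$ for $u'=u+\alpha v$, $\alpha\in\Fq^\times$. Hence it has no pole along any line $\alpha u+\alpha'v=b$, with $\alpha,\alpha'\in\Fq$ and $b\in V$. These are the only possible poles, so $\kappa$ is a polynomial. It tends to $0$ as $u\to\infty$, so $\kappa=0$.

Thus $[r]$ is invariant under transpositions of adjacent vectors, and also under triangular changes of basis. These generate $\mathrm{GL}_n(\Fq)$, and Lemma \ref{invariant} applies.
\end{proof}

For finite spaces $U,V$ we have the Taylor expansions at $t=0$
\begin{equation}\label{taylor}
\begin{aligned}
S_j(t^{-1}V+U,u)&=S_j(U,u)+\sum_{i\geq0}\tbinom{-j}it^{i+j}T_{i+j}(V)\sum_{b\in U}(u+b)^i,\\
T_j(t^{-1}V+U)&=T_j(U)+\sum_{i\geq0}\tbinom{-j}it^{i+j}T_{i+j}(V)\sum_{b\in U}b^i.
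\end{aligned}
\end{equation}
By \eqref{vanish}, both sums over $i$ are divisible by $t^{q^{\dim U}}$. Let $\bu=(u_1,u_2,\dots)$ be an infinite flag, with spans $U_i$. We may then define
\[ F_r(V,\bu)=\sum_{i\geq1}\Big(r(t^{-1}V+U_{i-1},u_i)-r(U_{i-1},u_i)\Big)=\sum_{a\geq1}F_{r,a}(V,\bu)\,t^a. \]
If $q^n>a$, only the first $n$ terms contribute to $F_{r,a}$. By \eqref{taylor}, $F_{r,a}$ is then a polynomial of weight $a$ in the $\epsilon_i(V)$. Its coefficients are homogeneous rational functions of $u_1,\dots,u_n$, of degree $a-k$, with denominator dividing $\prod_{b\in U_n\setminus0}b^k$.

\begin{proposition}\label{criterion}
If $F_{r,a}=0$ for all $a<k$, then either $r\in\Delta\cE_\Ci$, or $k$ is odd and $r\in\Ci S_k$.
\end{proposition}

\begin{proof}
For $c\in\cE_\Ci$ the sum defining $F_{\Delta c}$ telescopes:
\begin{equation}\label{tele}
F_{\Delta c}(V,\bu)=c(0)-c(t^{-1}V).
\end{equation}
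Fix $V$ and $\bu'=(u_2,u_3,\dots)$. Each term of $F_r$ lies in $u_1^{-k}\Ci[[t,u_1]]$, so we may expand in $u_1$ first. For $j\geq1$, the coefficient of $u_1^{-j}$ in $F_r$ is
\[ c_j(t^{-1}V)-c_j(0)+F_{r_j}(V,\bu')=-F_{\partial_jr}(V,\bu'). \]
So if $t^m$ divides $F_r$ identically, it divides every $F_{\partial_jr}$.

We claim that if $r'$ has even weight $k'<m$ and $t^m$ divides $F_{r'}$, then $r'=0$. By induction on $k'$, the $\partial_jr'$ of even weight vanish. Lemma \ref{curvature} gives $r'=\Delta c$ with $c$ of weight $k'$, and \eqref{tele} shows that $c$ is constant. This proves the claim.

Apply the claim with $m=k$ to the $\partial_jr$ of even weight, and conclude by Lemma \ref{curvature}.
\end{proof}

\section{Interpolation of power sums}\label{sec:interp}

In this section the curve $X$ is arbitrary. For $r\in R$ and a divisor $D$, put $r(D)=r(\cL(D),v_D)$, where $v_D$ is a monic element of $\cL(D+\infty)\setminus\cL(D)$. If there is no such element and $r\in R^+$, put $r(D)=0$. Thus $[r](D+\infty)=[r](D)+r(D)$ for $r\in R^+$.

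\subsection{The Hilbert cover}

Let $\Fr$ denote the $q$-Frobenius morphism, and set
\[ Y=\{(e,x)\in\Jac(X)\times X:\ \Fr(e)-e=x-\infty\}. \]
By geometric class field theory \cite[Chapter VI]{Ser88}, $Y$ is a geometrically connected \'etale cover of $X$ whose function field is $K$-isomorphic to $H$. Let $\Xi\in X(K)$ be the tautological point, and $\Xi^{(i)}=\Fr^i\Xi$. Lift $\Xi$ to the point $y_0=(e_0,\Xi)\in Y(H)$ which reduces at $\infty$ to $o=(0,\infty)$. To a divisor $D$ of degree $g-1+n$, $n\geq0$, attach
\[ y_D=\big(\Fr^ne_0-(D-\deg D\cdot\infty),\ \Xi^{(n)}\big)\in Y(H). \]
Then $y_{D+\infty}=\Fr y_D$. Put $\cK=\Kb(Y)$. For $\rho=\rho_0S^k$ with $\rho_0\in\cK$, write $\rho(D)=\rho_0(y_D)S(D)^k$. This is defined when $\deg D$ is large.

\begin{proposition}\label{interp}
There are $\beta\in\cK^\times$ and $\beta_1,\beta_2,\ldots\in\cK$ such that, for each $i$ and all $D$ of large degree,
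\[ S(D+\infty)=\beta(y_D)S(D),\qquad \epsilon_i(D)=\beta_i(y_D)S(D)^{q^i-1}. \]
\end{proposition}

\begin{proof}
For $y=(e,x)\in Y$, let $\mathcal N_y$ be the divisor class $e_0-e+(g-1)\infty$. If it is not effective, then $\mathcal N_y+\infty$ contains a unique effective divisor $\Theta_y$. When $\Theta_y$ and $\Theta_{\Fr y}$ are defined, the equation of $Y$ provides functions $f_y,f'_y$ on $X$, with leading coefficient $1$ at $\infty$ and with divisors
\[ (f_y)=\Theta_y^{(1)}-\Theta_y+x-\Xi,\qquad (f'_y)=\Theta_{\Fr y}-\Theta_y+x-\infty. \]
Here the exponent $(i)$ raises all coefficients to the power $q^i$.

Let $\deg D=g-1+n\geq2g$ and $y=y_D$. Then $\ell(D)=n$, and $\mathcal N_y$ is the class of $D-\Xi-\dots-\Xi^{(n-1)}$. It is not effective, because the Moore determinant of a basis of $\cL(D)$ is non-zero. As in \cite{CNP23}, consider
\[ \psi_D=\sum_{a\in v_D+\cL(D)}a\otimes a^{-1}\in\cL(D+\infty)\otimes\Kb. \]
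This function on $X_\Kb$ has leading coefficient $S(D)\neq0$. By \eqref{vanish} it vanishes at $\Xi,\dots,\Xi^{(n-1)}$. So its divisor is $\Theta_y+\Xi+\dots+\Xi^{(n-1)}-D-\infty$, and
\[ \psi_D^{(1)}=S(D)^{q-1}f_y\psi_D,\qquad \psi_{D+\infty}=\frac{S(D+\infty)}{S(D)}f'_y\psi_D. \]
For $i\geq1$ we have $\psi_D^{(i)}(\Xi)=S_{q^i-1}(D)$. In particular $\psi_D^{(1)}(\Xi)=S(D)^{q-1}\neq0$. Therefore
\begin{equation}\label{values}
\frac{S_{q^i-1}(D)}{S(D)^{q^i-1}}=\big(f_y^{(1)}\cdots f_y^{(i-1)}\big)(\Xi),\qquad \frac{S(D)}{S(D+\infty)}=(f'_y)^{(1)}(\Xi).
\end{equation}
By semicontinuity, $\Theta_y$, $f_y$ and $f'_y$ are defined at the generic point of $Y_\Kb$. They commute with specialization outside a finite set. So the right-hand sides in \eqref{values} are values of rational functions of $y$.

Finally, multiply the equation $e_{\cL(D)}(a)=1/S(D)$ by $a^{-q^k}$, $k\geq1$, and sum over $a\in v_D+\cL(D)$. By \eqref{vanish},
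\[ \sum_{i=0}^{k-1}\epsilon_i(D)S_{q^{k-i}-1}(D)^{q^i}=S(D)^{q^k-1}. \]
The coefficient of $\epsilon_{k-1}(D)$ is a power of $S(D)$, so this gives the $\beta_i$ by induction.
\end{proof}

Map $R_\Kb$ to $\cK[S^{\pm1}]$ by $\epsilon_i\mapsto\beta_iS^{q^i-1}$. Define an endomorphism $\sigma$ of $\cK[S^{\pm1}]$ by $\sigma\rho_0=\rho_0\circ\Fr$ and $\sigma S=\beta S$, and again put $\Delta=\sigma-1$. Then $(\sigma\rho)(D)=\rho(D+\infty)$ in large degree, so this agrees with $\sigma$ on $\cE$.

\begin{definition}
A homogeneous $r\in R^+_\Kb$ of weight $k$ is \emph{exact} if its image equals $\Delta\rho$ for some $\rho\in\cK S^k$.
\end{definition}

The homogeneous elements of $\Delta\cE_\Kb$ are exact on every curve.

Let $z\in\Fq(Y)$ be a local parameter at $o$, so that $\sigma z=z^q$. Put $D_d=(g-1+d)\infty$. Then $v_\infty(z(y_{D_d}))=q^d$. The product defining $e_V(v)=1/S$ shows that $v_\infty(S(D_{d+1})/S(D_d))=q^{d+1}$ for large $d$. Set $\ord(\rho_0S^k)=\ord_o\rho_0+kq/(q-1)$. For homogeneous $\rho\neq0$ we obtain
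\begin{equation}\label{ord}
v_\infty(\rho(D_d))=q^d\ord\rho+O(1),\qquad \ord\sigma\rho=q\ord\rho.
\end{equation}

\subsection{Finite places}

A \emph{prime} will be an element $\wp\in A_+$ which generates a prime ideal. There are infinitely many, and they split completely in $H$. We write $e=\deg\wp$ and extend $v_\wp$ to $\Kb$. If $\wp$ is outside the support of $D$, then
\begin{equation}\label{split}
\cL(D+e\infty)=V\oplus\wp\cL(D),
\end{equation}
where the non-zero elements of $V$ are $\wp$-adic units. With this $V$ and $U=\cL(D)$, the expansions \eqref{taylor} converge $\wp$-adically at $t=\wp$, for any $\wp$-integral $u$.

\begin{lemma}\label{padic}
Let $\rho\in\cK S^k$ with $k\geq1$, and let $D$ be a divisor. For all but finitely many $\wp$, the difference $\rho(D+(j+e)\infty)-\wp^{-k}\rho(D+j\infty)$ tends to $0$ $\wp$-adically as $j\to\infty$.
\end{lemma}

\begin{proof}
We may assume $\deg D\geq2g$, so that $\ell(D+j\infty)\geq j$. By \eqref{split} and \eqref{taylor},
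\[ v_\wp\big(\wp S(D+(j+e)\infty)-S(D+j\infty)\big)\geq q^j, \]
while $S(D+j\infty)$ has a pole of order $O(j)$.

Write $\rho=\rho_0S^k$. The point $y_D$ reduces to a point $\bar y\in Y(\mathbb F_{q^e})$ above $\wp$. For all but finitely many $\wp$, the function $\rho_0$ is regular at the constant points $\Fr^j\bar y$. A local parameter defined over $\Fq$ at these points has valuation at least $q^j$ at $\Fr^jy_D$. So $\rho_0(\Fr^jy_D)-\rho_0(\Fr^j\bar y)$ has valuation at least $q^j-O(1)$. Since $\Fr^j\bar y$ has period $e$ in $j$, the lemma follows.
\end{proof}

Suppose that $r$ is exact of weight $k$, with image $\Delta\rho$. Then $[r](D+j\infty)-\rho(D+j\infty)$ equals a constant $\lambda(D)\in\Kb$ for large $j$. By Lemma \ref{padic}, for all but finitely many $\wp$ we have the $\wp$-adic limit
\begin{equation}\label{limit}
\lim_{j\to\infty}\Big([r](D+(j+e)\infty)-\wp^{-k}[r](D+j\infty)\Big)=\lambda(D)(1-\wp^{-k}).
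\end{equation}

\begin{corollary}\label{cor}
\begin{enumerate}
\item If $k\neq0$, then $\sigma$ fixes no non-zero element of $\cK S^k$.
\item If $k$ is odd, then $S_k$ is not exact.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By inverting, we may assume $k>0$. If $\sigma\rho=\rho$, then $\rho(j\infty)$ is constant for large $j$. The constant is $0$ by Lemma \ref{padic}.

(2) Suppose that $S_k$ has image $\Delta\rho$, and take $D=0$. The left-hand side of \eqref{limit} is a limit of sums of terms $a^{-k}$ with $\wp\nmid a$, so it is integral. Hence $\lambda(0)=0$, and $\rho(D_d)$ tends to $\zeta_A(k)\neq0$ in $\Ci$. By \eqref{ord}, $\ord\rho=0$. This is impossible, since $kq/(q-1)\notin\mathbb Z$.
\end{proof}

\section{Curves with many rational points}

Throughout this section we assume \eqref{hyp}. We put $N=\#\cX$, and we let $n$ be the least integer with $q^n>w$. Then $q^n\leq qw$, $2^n\leq2w$ and $n\leq w$.

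\subsection{Auxiliary results}

The first lemma follows from an inequality of Niederreiter and Xing \cite{NX96}, whose proof we recall.

\begin{lemma}\label{effective}
At most $3h/16$ divisor classes of degree $g-9$ are effective.
\end{lemma}

\begin{proof}
Let $a_i$ be the number of effective divisors of degree $i$. By Riemann--Roch, the zeta function of $X$ equals
\[ \sum_{i\leq g-2}a_i\big(x^i+q^{g-1-i}x^{2g-2-i}\big)+a_{g-1}x^{g-1}+\frac{hx^g}{(1-x)(1-qx)}. \]
By Weil's Riemann hypothesis it is non-positive at $x=q^{-1/2}$. So $2q^4a_{g-9}\leq h/(\sqrt q-1)^2\leq6h$.
\end{proof}

\begin{lemma}\label{divisor}
Let $G\in\Ci[u_1,\dots,u_n]$ be non-zero, of degree at most $wq^n$. There is a divisor $E$ such that:
\begin{enumerate}
\item $\ell(E)=n$ and $\ell(E-n\infty)=0$;
\item $\cL(E-y)=\cL(E)$ for at least $2w$ points $y\in\cX$;
\item $G(\bu)\neq0$ for a basis $\bu$ of $\cL(E)$ made of monic elements of increasing degrees.
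\end{enumerate}
\end{lemma}

\begin{proof}
All random choices below are uniform and independent. Choose a class $E$ of degree $g-1+n$ and points $x_1,\dots,x_n\in\cX$. Call the choice \emph{good} if the $x_i$ are distinct and
\[ \ell(E-n\infty)=\ell(E-x_1-\dots-x_n)=0. \]
A good choice satisfies (1).

\emph{Step 1: the choice is good with probability at least $2^{-n-33}$.} Choose a class $B$ of degree $g+7+n$ and points $x_1,\dots,x_{n+16}\in\cX$. By Lemma \ref{effective} and Serre duality, with probability at least $1-\frac38-(n+16)^2/N\geq\frac12$, the points are distinct, $B-n\infty$ is non-special, and $\ell(B-\sum x_i)=0$. In that case $\ell(B-n\infty)=8$, $\ell(B)=n+8$, and the evaluations at the $x_i$ span the dual of $\cL(B)$.

Select $8$ evaluations, indexed by $I$, which give a basis of the dual of $\cL(B-n\infty)$. Complete them by $n$ others, indexed by $I'$, to a basis of the dual of $\cL(B)$. Then $(B-\sum_{i\in I}x_i,(x_i)_{i\in I'})$ is good. For fixed $(I,I')$ this pair is uniformly distributed. There are $(n+16)!/(n!\,8!\,8!)\leq2^n4^{16}$ possible $(I,I')$, which gives the bound.

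\emph{Step 2: the choice is good and violates (2) with probability at most $2wq^{n+1}/N$.} Write $E=B-x$, with a random class $B$ of degree $g+n$ and a random $x\in\cX$. If $\ell(E)=n$, then $\ell(B)=n+1$. Partition $\cX$ according to the subspace $\cL(B-y)$ of $\cL(B)$. There are at most $q^{n+1}$ parts. Any $y\neq x$ in the part of $x$ satisfies $\cL(E-y)=\cL(E)$. So (2) can fail only if this part has at most $2w$ elements.

\emph{Step 3: the choice is good and violates (3) with probability at most $nwq^{2n}/N$.} Fix a divisor $B$ with $\deg B=g-1$ and $\ell(B)=0$, and let $E=B+x_1+\dots+x_n$. For $x\in\cX$ write $\cL(B+x)=\Fq b_x$. The $b_x$ are distinct. Let $m$ be the multiplicity of $\infty$ in $B$, and partition $\cX$ according to $\pi^mb_x\bmod\pi^n$. There are at most $q^n$ parts.

For a good choice, the $b_{x_i}$ form a basis of $\cL(E)$, and multiplication by $\pi^m$ identifies $\cL(E)$ with $\Fq[[\pi]]/(\pi^n)$. Define $u_i\in\cL(E)$ by $\pi^mu_i\equiv\pi^{n-i}$. The invertible matrix expressing $\bu$ in terms of the $b_{x_i}$ depends only on the parts $\cX_i$ containing the $x_i$. So on $\cX_1\times\dots\times\cX_n$, the value $G(\bu)$ is given by a non-zero polynomial in the $b_{x_i}$ of degree at most $wq^n$. It has at most $wq^n\sum_i\prod_{j\neq i}\#\cX_j$ zeros there. Summing over all such products gives at most $nwq^{2n}N^{n-1}$ zeros.

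The probabilities in Steps 2 and 3 add up to at most $3q^2w^4/N$. By \eqref{hyp} this is less than $2^{-34}/w\leq2^{-n-33}$.
\end{proof}

\subsection{A key theorem}

\begin{theorem}\label{key}
Assume \eqref{hyp}. Every exact $r\in R^+_\Kb$ of weight $k\leq w$ lies in $\Delta\cE_\Kb$.
\end{theorem}

\begin{proof}
Suppose not. By Proposition \ref{criterion} and Corollary \ref{cor}(2), there is a least $a$ with $F_{r,a}\neq0$, and $0<a<k$. Take a non-zero coefficient of $F_{r,a}$ and multiply it by $\prod_{b\in U_n\setminus0}b^k$. Apply Lemma \ref{divisor} to the resulting polynomial. We obtain $E$, $\bu$ and a set $J$ of $2w$ points as in (2), such that $c=F_{r,a}(\cdot,\bu)\in\cE_\Kb$ is non-zero.

For $I\subset J$ put $D_I=E-n\infty-\sum_{y\in I}y$. Then
\[ \cL(D_I+j\infty)=U_j\qquad(0\leq j\leq n). \]
Choose a prime $\wp$ outside the supports of the $D_I$, of degree $e$ so large that:
\begin{itemize}
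\item \eqref{limit} holds for every $D_I$;
\item each $D_I+e\infty$ is non-special, with $\ell(D_I+e\infty)>n$;
\item the coefficients of $r$ and of $c$, the elements of $U_n$ and the constants $\lambda(D_I)$ are zero or $\wp$-adic units.
\end{itemize}
As $\cL(D_I)=0$, the spaces $V_I=\cL(D_I+e\infty)$ inject into the residue field at $\wp$. They are cut out in $V_\emptyset$ by independent linear forms indexed by $I$. Lemma \ref{hyperplanes}, applied to their reductions, gives $I$ such that $c(V_I)$ is a unit. Put $D=D_I$ and $V=V_I$.

The left-hand side of \eqref{limit} equals
\begin{equation}\label{series}
[r](D+e\infty)+\sum_{j\geq0}\omega_j,\qquad \omega_j=r(D+(j+e)\infty)-\wp^{-k}r(D+j\infty).
\end{equation}
The first term is integral, since the non-zero elements of $V$ are units. For $j\leq n$ we have $\cL(D+(j+e)\infty)=V\oplus\wp U_j$, so
\[ \sum_{j<n}\omega_j=\wp^{-k}\sum_{i=1}^n\Big(r(\wp^{-1}V+U_{i-1},u_i)-r(U_{i-1},u_i)\Big). \]
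The sum on the right is the value at $t=\wp$ of a power series with integral coefficients and with leading term $c(V)t^a$. Hence $\sum_{j<n}\omega_j$ has valuation $a-k$.

We claim that $\omega_j$ is integral for $j\geq n$. Put $U=\cL(D+j\infty)$, and write $\cL(D+(j+e)\infty)=V'\oplus\wp U$ as in \eqref{split}. Let $\mu$ be the largest valuation of a non-zero element of $\cL(D+(j+1)\infty)$. Since $\cL(D)=0$, we have $j\geq\mu e$. Hence $\dim U\geq n+\mu$, and
\[ q^{\dim U}\geq(w+1)(\mu+1). \]
If $\cL(D+(j+1)\infty)=U+\Fq u$ with $u\notin U$ monic, then
\[ \omega_j=\wp^{-k}\big(r(\wp^{-1}V'+U,u)-r(U,u)\big). \]
By \eqref{taylor}, this has valuation at least $q^{\dim U}-k\mu-k\geq0$. Otherwise $\omega_j=r(V'+\wp U,v)$, where all the elements of $v+V'$ are units. The binomial expansion and \eqref{vanish} show that each $S_i(V'+\wp U,v)$ has valuation at least $q^{\dim U}-1$. The coefficients $c_i(V'+\wp U)$ of $r$ have valuation at least $-k(\mu+1)$. This proves the claim.

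So \eqref{series} has valuation $a-k$, strictly between $-k$ and $0$. But $\lambda(D)(1-\wp^{-k})$ is zero or has valuation $-k$. This contradicts \eqref{limit}.
\end{proof}

\section{Universal relations among multiple zeta values}\label{sec:relations}

\subsection{A form of Mahler's method}

Denis observed that Mahler's method applies to periods in positive characteristic (see \cite{Den06,Fer18}). We give a self-contained version. The dimension count is in the spirit of Adamczewski and Faverjon \cite{AF23}.

Let $L\subset\Kb$ be a finite extension of $H$. For $x\in L$, let $\hgt(x)$ be the degree of its divisor of poles. Then $|v_\infty(x)|\leq\hgt(x)$ if $x\neq0$. Fix a non-principal ultrafilter on the positive integers. In the corresponding ultrapower of $L$, the classes of sequences $(x_d)$ with $\hgt(x_d)=O(q^d)$ form a field $\cF$. It carries the real valuation
\[ \nu(x)=\lim q^{-d}v_\infty(x_d), \]
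the limit being taken along the ultrafilter. The map $\rho_0\mapsto(\rho_0(\Fr^dy_0))_d$ embeds $L(Y)$ in $\cF$, and $\nu$ restricts to $\ord_o$. So the completion $\widehat\cF$ contains $L((z))$. Let $\cK'$ be the algebraic closure of $L(Y)$ in $L((z))$.

\begin{lemma}\label{mahler}
The extension $\cK'/L(Y)$ is separable. The fields $\cF\cK'$ and $L((z))$ are linearly disjoint over $\cK'$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_n\in\cF$ be algebraically independent over $L(z)$. We show that they remain so over $L((z))$. Multiplying by powers of $z$, we may assume $\nu(x_i)\geq0$. Suppose that $G(x_1,\dots,x_n)=0$, where $G$ has coefficients in $L[[z]]$ and is non-zero modulo $z$.

Let $B_m$ be the module of polynomials over $L[[z]]$ in $n$ variables, of degree at most $m$. The quotient $B_m/GB_{m-\deg G}$ is free of rank $O(m^{n-1})$. The polynomials over $L$ in $z$ and these variables, of total degree at most $m$, form a space of dimension at least $m^{n+1}/(n+1)!$. So for large $m$ a non-zero such polynomial $Q$ lies in $GB_{m-\deg G}+z^{\lfloor cm^2\rfloor}B_m$, where $c>0$ does not depend on $m$. Thus $x=Q(z,x_1,\dots,x_n)$ satisfies $\nu(x)\geq\lfloor cm^2\rfloor$. On the other hand $x\neq0$, and $\hgt(x_d)\leq c'mq^d+O_Q(1)$ with $c'$ independent of $m$. So $\nu(x)\leq c'm$, a contradiction for large $m$.

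Thus $\cF\cK'$ and $L((z))$ are free over $\cK'$. The derivations of $L(z)$ extend to $L((z))$, so this extension is separable. It follows that $\cK'/L(z)$ is separable and that $L((z))/\cK'$ is regular. A regular extension is linearly disjoint from any extension from which it is free \cite[VIII, Theorem 4.12]{Lan02}.
\end{proof}

\subsection{Linear independence}

The next result holds for every curve.

\begin{proposition}\label{independence}
Let $C\subset\oC$ be a graded subcoalgebra. Suppose that no non-zero homogeneous element of $(C\cap M)_\Kb$ is exact. Then $\zeta_A$ is injective on $\Kb[\epsilon_1]\otimes C$.
\end{proposition}

\begin{proof}
Suppose that $f\neq0$ lies in the kernel. We may truncate $C$ to bounded weight. Choose $L$ so that $f$, $\beta$ and the finitely many $\beta_i$ involved are defined over $L$. Extend $\sigma$ to $L((z))$ by $z\mapsto z^q$, linearly over $L$. It preserves $\cK'$. Through \eqref{shift}, it acts on
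\[ \mathfrak D=\cK'[S^{\pm1}]\otimes C\qquad\text{and}\qquad\widehat{\mathfrak D}=L((z))\otimes_{\cK'}\mathfrak D. \]

\emph{Step 1: if $\rho\in\cK'S^k$, $k\neq0$ and $\Delta\rho\in L(Y)S^k$, then $\rho\in L(Y)S^k$.} Let $Q$ be the minimal polynomial of $\rho$ over $L(Y)(S)$, and $m$ its degree. Then $Q^\sigma(x+\Delta\rho)=Q(x)$. So $\sigma$ fixes the discriminant of $Q$, which is a non-zero element of $L(Y)S^{km(m-1)}$. Corollary \ref{cor}(1) gives $m=1$. By the same corollary, the elements of $\cK'[S^{\pm1}]$ fixed by $\sigma$ have weight $0$, and so lie in $L$.

\emph{Step 2: the elements of $\mathfrak D$ fixed by $\sigma$ lie in $L$.} Suppose that a fixed element involves a non-empty word, and let $(b_1,\dots,b_m)$ be a longest one. Consider the operator which removes the suffix $(b_2,\dots,b_m)$ and kills the words without this suffix. It preserves $C$ and commutes with $\sigma$. It gives a fixed element $\rho+\sum\rho_i[m_i]$, where the $m_i$ form a homogeneous basis of $C\cap M$ and some $\rho_i$ is non-zero. By \eqref{shift} the $\rho_i$ are fixed, hence lie in $L$, and $\sum\rho_im_i$ has image $-\Delta\rho$. By Step 1 its homogeneous components are exact, contrary to the hypothesis.

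\emph{Step 3: the sequence $\sigma^nf$ converges to a non-zero fixed element $\widehat f\in\widehat{\mathfrak D}$.} The sequence stays in a space of finite dimension over $L((z))$. By \eqref{ord}, the images of homogeneous elements of $\cE$ have order at least $0$, and those of $R^+$ have positive order. Since $\sigma$ multiplies orders by $q$, the expressions $\sigma^n\epsilon_1=\epsilon_1-\sum_{i<n}\sigma^iS^{q-1}$ and
\[ \sigma^n[b_1|\cdots|b_m]=\sum_{j=0}^m\ \sum_{n>i_1>\dots>i_j\geq0}\sigma^{i_1}(b_1)\cdots\sigma^{i_j}(b_j)\,[b_{j+1}|\cdots|b_m] \]
converge. The limit $\widehat\epsilon_1\in L((z))S^{q-1}$ is non-zero, because $\zeta_A(\epsilon_1)\neq0$ gives $\ord\epsilon_1=0$. If a longest word in $f$ has coefficient $Q(\epsilon_1)$, then its coefficient in $\widehat f$ is $Q(\widehat\epsilon_1)\neq0$.

\emph{Step 4: conclusion.} The elements $S(D_d)$ and $[\bb](D_d)$ are polynomials over $\Fq$, of bounded degree, in the $1/a$ with $a\in A$ and $\deg a\leq g+d$. Up to a constant factor, their heights are therefore at most
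\[ \sum_{P\text{ place}}\deg P\Big\lfloor\frac{g+d}{\deg P}\Big\rfloor=\sum_{j=1}^{g+d}\#X(\mathbb F_{q^j})=O(q^d). \]
So evaluation at the $D_d$ defines an $L((z))$-linear map $\ev:\widehat{\mathfrak D}\to\widehat\cF$, with $\ev(\mathfrak D)\subset\cF\cK'$. We have $\ev(\sigma^nf)=(f(D_{d+n}))_d$. The difference $f(D_{d+1})-f(D_d)$ is a bounded multiple of $S(D_d)$, and $f(D_d)\to0$. Hence $\nu(\ev(\sigma^nf))\geq q^n$, and $\ev(\widehat f)=0$.

Write $\widehat f=\sum a_i\otimes f_i$, with $f_i\in\mathfrak D$ and with $a_i\in L((z))$ linearly independent over $\cK'$. The $\cK'$-span $W$ of the $f_i$ is the smallest subspace with $\widehat f\in L((z))\otimes W$. Since $\sigma\widehat f=\widehat f$, it lies in the span of the $\sigma f_i$. Comparing dimensions gives $\sigma W\subset W$. By Lemma \ref{mahler}, $\ev(W)=0$.

Order the monomials $S^j[\bb]$ totally, with shorter words first. Choose a non-zero $x\in W$ whose largest monomial $S^j[\bb]$ is as small as possible and has coefficient $1$. Then $\sigma x-\beta^jx\in W$ involves only smaller monomials, so it is zero. Thus $S^{-j}x$ is fixed by $\sigma$, and Step 2 gives $x=S^j$. But $\ev(S^j)\neq0$, a contradiction.
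\end{proof}

\subsection{Algebraic relations}

\begin{theorem}\label{main}
Assume \eqref{hyp}. The kernel of $\zeta_A$ on $\fC^{(w)}_\Kb$ is the ideal generated by the relations \eqref{euler} with $q^i-1\leq w$.
\end{theorem}

\begin{proof}
Let $C\subset\oC$ be the subalgebra generated by the elements of weight at most $w$. It is a Hopf subalgebra. We check the hypothesis of Proposition \ref{independence}. Let $m\in(C\cap M)_\Kb$ be a non-zero exact element of least weight $k$. By Theorem \ref{key}, $k>w$, so $m$ is decomposable in $C_\Kb$.

In a connected graded commutative Hopf algebra over a perfect field of characteristic $p$, a decomposable primitive element is a $p$-th power \cite[Proposition 4.21]{MM65}. Since $\oC_\Kb\otimes_\Kb\oC_\Kb$ is reduced, the $p$-th root $m'\in C_\Kb$ of $m$ is primitive. In $R^+_\Kb$ we have $m'^p\equiv m$ modulo $\Delta\cE_\Kb$. So $m'^p$ is exact, say with image $\Delta\rho$. Now $\sigma\cK=\cK^q$ and $p\mid k$, so $\rho=\sigma\rho-m'^p$ is the $p$-th power of some $\rho'\in\cK S^{k/p}$. Then $m'$ has image $\Delta\rho'$, contrary to the minimality of $k$.

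By Proposition \ref{independence} and \eqref{ideal}, the kernel of $\zeta_A$ on $\cE_\Kb\otimes C$ is $\mathcal I\otimes C$. Since $\delta$ is multiplicative, $\delta(\fC^{(w)})\subset\fC\otimes C$. Taking the coefficient of the empty word in the first factor gives $\fC^{(w)}\subset\cE\otimes C$. So the kernel on $\fC^{(w)}_\Kb$ is its intersection with $\mathcal I\fC_\Kb$. By Proposition \ref{hopf}, $\fC^{(w)}$ is the polynomial ring on those $\epsilon_i$ and $\xi_j$ which have weight at most $w$. The theorem follows.
\end{proof}

\section{Applications}

\subsection{Dimensions and transcendence degrees}

\begin{theorem}\label{dimension}
For every $A$, the $\Kb$-span of the multiple zeta values of weight $k$ has dimension at most $d_k$. Under \eqref{hyp}, equality holds for $k\leq w$, and the values of weight at most $w$ generate a polynomial algebra over $\Kb$ of transcendence degree
\[ \sum_{k=1}^w\frac1k\sum_{j\mid k}\mu(k/j)(2^j-1)\ -\ \#\{i\geq2:\ q^i-1\leq w\}, \]
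where $\mu$ is the M\"obius function.
\end{theorem}

\begin{proof}
The map $\zeta_A$ factors through $\fC_\Kb/\mathcal I\fC_\Kb=\Kb[\epsilon_1,\xi_1,\xi_2,\dots]$, whose Hilbert series is \eqref{dk}. Under \eqref{hyp}, it is injective on the subring generated in weights at most $w$, by Theorem \ref{main}. If $\fC$ has $n_k$ polynomial generators of weight $k$, then $\prod_k(1-x^k)^{-n_k}=(1-x)/(1-2x)$. So $\sum_{j\mid k}jn_j=2^k-1$, and M\"obius inversion gives the formula.
\end{proof}

\subsection{Linear independence over the function field}

\begin{theorem}\label{overK}
Under \eqref{hyp}, the $\zeta_A(\fs)$ of weight at most $w$ are linearly independent over $K$.
\end{theorem}

\begin{proof}
Write a relation as $\sum c_\bb[\bb]$ with $c_\bb\in\cE_K$. Let $c$ be a homogeneous component of some $c_\bb$. It has weight at most $w$, and it lies in $\mathcal I$ by Theorem \ref{main}. So $c$ vanishes at the coefficients of $e_A$, and by homogeneity at those of $\exp_\phi$. Being defined over $K$, it vanishes at all the conjugates of $\exp_\phi$. Hence $c(\mathfrak a)=0$ for every non-zero ideal $\mathfrak a$ of $A$. Apply Lemma \ref{hyperplanes} to $V=A$ and the evaluations at $2w$ points of $\cX$. The $V_I$ are ideals, so $c=0$.
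\end{proof}

\begin{remark}
In particular, no non-trivial $\Fq$-linear relation among multiple zeta values holds on all curves. Also, under \eqref{hyp}, no value of depth at least $2$ and weight $k\leq w$ is a $K$-multiple of $\zeta_A(k)$. Lara Rodr\'iguez and Thakur \cite{LRT20} suggested that such values might be rare or absent when $h>1$.
\end{remark}

\subsection{Curves of small gonality}

We end by showing that Theorem \ref{overK} fails in large weight on every curve.

\begin{proposition}\label{gonality}
If $K$ contains a non-constant function $\theta$ of degree $\gamma$, then the multiple zeta values of weight $(q^{\gamma+1}-1)^2/(q-1)$ are linearly dependent over $K$.
\end{proposition}

\begin{proof}
Put $\mathbf e=\sum\epsilon_i\tau^i$ and $\mathbf e\theta\mathbf e^{-1}=\sum a_i\tau^i$. For $i\geq1$, the element $a_i\in\cE_K$ has weight $q^i-1$. It equals $(\theta^{q^i}-\theta)\epsilon_i$ plus a polynomial in $\epsilon_1,\dots,\epsilon_{i-1}$, so the $a_i$ are algebraically independent. The determinant
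\[ c=\det\big(a_{i-j}^{q^j}\big)_{\gamma<i\leq2\gamma+1,\ 0\leq j\leq\gamma} \]
has the stated weight. It is non-zero, as one sees by setting $a_{\gamma+1}=1$ and the other $a_i$ to $0$. We show that $\zeta_A(c)=0$.

The ideals $\mathfrak a=A\cap\theta^{-1}A$ and $\theta\mathfrak a$ have codimension at most $\gamma$ in $A$. By \eqref{factor}, $e_A=Pe_{\mathfrak a}=Q\theta e_{\mathfrak a}\theta^{-1}$, with $P,Q\in\Ci[\tau]$ of degree at most $\gamma$. So $e_A\theta e_A^{-1}=Q\theta P^{-1}$. Linear algebra in $\Ci[\tau]/\Ci[\tau]P$ gives $P'\neq0$ with $\deg P'\leq\deg P$ and $P'Q\theta\in\Ci[\tau]P$. Then $P'e_A\theta e_A^{-1}$ is a polynomial of degree at most $\gamma$. So the coefficients of $P'$ form a non-zero vector in the kernel of the matrix $(\zeta_A(a_{i-j})^{q^j})$.
\end{proof}

\end{document}
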